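# Diamond can fail at a weakly compact cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relative to a supercompact limit of supercompact cardinals, we prove that $\Diamond_\theta$ can fail at a weakly compact cardinal $\theta$. In fact $\theta$ can be $\Pi^1_n$-indescribable for every $n$. A variant of the forcing shows that GCH is consistent with the failure of diamond at an inaccessible cardinal.

## 1. Introduction

The principle $\Diamond_\theta$ asserts that there is a sequence $\langle s_\alpha:\alpha<\theta\rangle$ such that, for every $X\subseteq\theta$, the set $\{\alpha:X\cap\alpha=s_\alpha\}$ is stationary. It holds at every subtle cardinal (Jensen–Kunen [9]). Under GCH it holds at every successor cardinal above $\omega_1$ (Gregory and Shelah; see [11]). Ben-Neria and Zhang [4] list the following as two of the main problems of the area.

1. Can diamond fail at a weakly compact cardinal?
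2. Can diamond fail at an inaccessible cardinal under GCH?

The best previous results are these.

- The stronger principle $\Diamond_\theta(\mathrm{Reg})$ can fail at a weakly compact cardinal (Woodin), at an indescribable cardinal (Hauser [8]), and at a strongly unfoldable cardinal (Džamonja–Hamkins [5]).
- Using Radin forcing, Woodin made $\Diamond_\theta$ fail at a greatly Mahlo cardinal; see also [2, 7]. Ben-Neria [1] added strong simultaneous stationary reflection. Ben-Neria and Zhang [3] added the nonexistence of amenable $C$-sequences. Failure at a Mahlo cardinal already requires measurable cardinals of high Mitchell order (Zeman [12]).
- Radin forcing cannot solve either problem. Diamond holds in a Radin extension if $\theta$ is weakly compact there [3], or if the ground model satisfies GCH and $\theta$ stays regular (Cummings–Magidor; see [4]). The overlapping-extender method of [4] destroys weak compactness.

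We answer both questions.

**Theorem A.** *Let $\theta$ be supercompact and a limit of supercompact cardinals. There is a $\theta^+$-c.c. forcing extension in which $\Diamond_\theta$ fails and $\theta$ is $\Pi^1_n$-indescribable for every $n$. In particular, $\theta$ is weakly compact there.*

**Theorem B.** *Assume GCH, and let $\theta$ be an inaccessible limit of supercompact cardinals. There is a forcing extension in which GCH holds, $\theta$ is inaccessible, and $\Diamond_\theta$ fails.*

**The method.** For each candidate diamond sequence we add a set $X$ and a club on which $X$ is never guessed. The difficulty arises at the limit $\alpha$ of a chain of conditions: the guess at $\alpha$ may be decided later, with knowledge of $X\cap\alpha$.

We therefore build initial segments at random, with respect to complete ultrafilters, and write into $X$ a random sample of a *secret* $S\subseteq\theta$. An almost surely correct guess would compute $S$ inside a model that omits $S$. The forcing uses all assignments of secrets at once, which makes it homogeneous. For indescribability we hide the true generic at $\theta$ among many copies of it.

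The limit step is modelled on Magidor forcing [10]. The use of copies is inspired by the argument of Woodin and Hauser [8]. The proofs use only standard facts about forcing and supercompactness.

## 2. Points and measures

Throughout, $\theta$ is an inaccessible limit of supercompact cardinals, and $\kappa(\eta)$ is the least supercompact cardinal above $\eta$. As usual, we treat $V$ as a countable transitive model, so that generic objects exist. All statements about them translate into statements in $V$ about forcing.

A **point** is a function $z:\eta\to2$, with $|z|:=\eta<\theta$, such that $V[z]$ is a generic extension of $V$ by a poset of size $<\kappa(\eta)$. In $V[z]$, the cardinal $\theta$ is inaccessible and each $\kappa(\beta)$ with $\beta\ge\eta$ is supercompact.

For Theorem B we use the **GCH variant**: $V\models\mathrm{GCH}$, and points must also satisfy $V[z]\models\mathrm{GCH}$. Sections 2–6 apply to both versions.

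### Definable collections

An object **over** $z'$ is an element of $V[z']$, tagged with the point $z'$. It is **above** $z$ if $z\subseteq z'$. A collection $Y$ of objects above $z$, of bounded rank, is **$z$-definable** if membership of an object over $z'$ is expressed in $V[z']$ by one formula. The formula may mention $z'$, $V$, and a fixed parameter from $V[z]$.

We identify $Y$ with its code in $V[z]$. This is the set of triples $(Q,q,\tau)$ such that $Q\in V_\theta[z]$, $\tau$ is a nice name, and $q$ forces $\tau\in Y$. Elementary embeddings act on codes. All sets and functions of generic objects below are definable in this sense. We use four standard facts.

**(D1)** Definability is preserved by complements, by unions of families in $V[z]$, and by quantification over objects over longer points.

**(D2)** Each element of $V[z']$ is $\tau(z')$ for a term $\tau$ with a parameter in $V$. Hence choices in $V[z']$ can be made definably in $z'$.

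**(D3)** Fix $\beta,\delta<\theta$, and consider objects of rank $<\delta$ over points of length $\beta$. A $z$-definable function on them, with values of rank $<\theta$, is determined by an element of $V_\theta[z]$. In particular, the ranks of its values are bounded below $\theta$. The reason is that fewer than $\theta$ triples $(Q,q,\tau)$ describe all these objects.

**(D4)** Consider the $z$-definable subsets of a $z$-definable collection of objects coded by sets of ordinals. They form a complete Boolean algebra in $V[z]$. A generic ultrafilter on it consists of exactly the sets containing one particular object. Indeed, the sets $\{\tau^g:g\text{ generic for }Q\}$ cover the collection. Below such a set, $Y\mapsto[\![\tau\in Y]\!]$ is an isomorphism onto the complete subalgebra generated by $\tau$.

### Good models

Let $\lambda=\beth_\omega(\theta)^+$. A **good model** is a $K\prec H(\lambda)$ of size $\theta$ that includes $V_\theta$, contains the function $\kappa(\cdot)$, and is closed under sequences of length $<\theta$.

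For a point $z$, the generic extension $K[z]$ is good in $V[z]$, and $K[z]\cap V=K$. Suppose a $z$-definable function assigns an element of $K[z']$ to each point $z'\supseteq z$ of a fixed length. Then, by the counting in (D3), the function belongs to $K[z]$.

### Measures

An **outcome** over $z$ of height $\beta\geq|z|$ is a pair $t=(z_t,h_t)$. Here $z_t\supseteq z$ is a point of length $\beta$, and $h_t:[|z|,\beta)\to\theta$ belongs to $V[z_t]$. We call $h_t$ the **hidden part**.

A **measure** over $z$ of height $\beta$ is a $\kappa(|z|)$-complete ultrafilter, in $V[z]$, on the $z$-definable sets of these outcomes. We write "a.e." and "a.s." as usual. A definition need only make sense a.s.; elsewhere it receives a trivial default value.

Let $\mu$ be a measure. Let $\nu$ definably assign to each of its outcomes $t$ a measure $\nu(t)$ over $z_t$, of a fixed height. Define
$$B\in\mu\otimes\nu\iff \text{for $\mu$-a.e. $t$ and $\nu(t)$-a.e. $t'$, }\ t^\frown t'\in B.$$
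The family $\nu$ is a.s. determined by $\mu\otimes\nu$. For if $\nu(t)\neq\nu'(t)$ a.s., choose $B_t\in\nu(t)\setminus\nu'(t)$ and consider $\{t^\frown t':t'\in B_t\}$.

## 3. The forcing

A **template** is a well-founded strict partial order $(I,\prec)$ in $V$ such that each $I_i=\{l:l\prec i\}$ has size at most $\theta$. It carries, for each $i$, a nice $\mathbb P(I_i)$-name $\dot s^i=\langle\dot s^i_\alpha:\alpha<\theta\rangle$, with $\dot s^i_\alpha$ forced to be a subset of $\alpha$. A **subtemplate** is a downward closed subset. It is **small** if it has size at most $\theta$.

We define templates and their forcings $\mathbb P(I)$ by recursion on the height of $\prec$. Thus all notions in this section are assumed to be known for each $I_i$.

**Scaffolds.** A scaffold is a system $\mathcal K=(K,(K_i^-,K_i)_{i\in I})\in V$ of good models such that
$$K\subseteq K_i^-\subseteq K_i,\qquad K_l\subseteq K_i^-\ \ (l\prec i),\qquad \mathcal P(\theta)\cap K_i\not\subseteq K_i^-.$$
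A subset of $\theta$ in $K_i\setminus K_i^-$ is a **secret** for $i$. A scaffold on a subtemplate extends to $I$ by recursion.

**Positions.** A **thread** on an interval of ordinals is a pair $(X,C)$ of subsets of the interval, where $C$ contains all its limit points. A **position** over $z$ is a family $a\in V[z]$ of threads on $[0,|z|)$, indexed by a set $d\subseteq I$ of size $<\kappa(|z|)$.

**Blocks.** Let $d$ be as above. A block $u\in V[z]$ over $(z,d)$ consists of:

- a scaffold $\mathcal K$;
- a height $\beta=\operatorname{ht}(u)\geq|z|$, and a domain $e$ with $d\subseteq e\subseteq I$ and $|e|<\kappa(\beta)$;
- a measure $\mu\in K[z]$ over $z$ of height $\beta$;
- functions $F_i\in K_i[z]$ on outcomes, for $i\in e$.

The value $F_i(t)$ is a thread on $[|z|,\beta)$ if $i\in d$, and on $[0,\beta)$ otherwise.

For a position $a$ over $z$ with domain $d$, let $a^\frown u(t)$ be the resulting position over $z_t$, with domain $e$. It does not record $h_t$. We identify blocks that differ only in the tuple $\langle F_i(t):i\in e\rangle$ on a null set. The **trivial block** has height $|z|$ and domain $d$.

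There are two ways to follow a block $u$.

**Kernels.** A kernel $p$ assigns to each outcome $t$ a block $p_t$ over $(z_t,e)$ with scaffold $\mathcal K$. These blocks have a common height and domain. The function giving the measure of $p_t$ must lie in $K[z]$. The function giving its $i$th thread function must lie in $K_i[z]$. Integration and concatenation then define a block $u\otimes p$.

We say that $u'$ **extends** $u$, written $u'\ge u$, if $u'=u\otimes p$ and $p_t$ is a.s. valid. Validity is defined below.

**Continuations.** A continuation $w$ assigns, $z$-definably, a valid block $w(z')$ over $(z',e)$ to each point $z'\supseteq z$ of length $\beta$. These blocks have a common scaffold, which may differ from $\mathcal K$. Continuations are ordered pointwise. Unlike a kernel, a continuation may use any parameters from $V[z]$, but it does not see the hidden part. Put
$$(a,u)[t,w]=\big(a^\frown u(t),\,w(z_t)\big).$$

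**Nodes.** A node is a pair $n=(a,u)$, where $a$ is a position over $z$ and $u$ is a valid block over $(z,\operatorname{dom}a)$. Its **level** is $|z|$. Its **extensions** are the pairs $(a,u')$ with $u'\geq u$. All these objects restrict to subtemplates by dropping threads.

Conditions will be sets of nodes. We write $n\Vdash\varphi$ if $n$ belongs to a condition forcing $\varphi$. Let $Y\subseteq\alpha$. A node of $I_i$ **predicts** $Y$ at $\alpha$ if it decides every statement $\xi\in\dot s^i_\alpha$, for $\xi<\alpha$, in agreement with $Y$. It **refutes** $Y$ at $\alpha$ if it decides one of them in disagreement with $Y$.

**Validity.** A block $u$ over $(z,d)$ is **valid** if the following holds for every $i\in d$, every position $a$ over $z$ with domain $d$, every $v\ge u{\restriction}I_i$, and every continuation $w$ of $v$.

> **(V)** For a.e. outcome $t$ of $v$, if $(X,C)$ is thread $i$ of $a^\frown u(t{\restriction}\operatorname{ht}(u))$, then there is no $\alpha\in C\setminus|z|$ at which $(a{\restriction}I_i,v)[t,w]$ predicts $X\cap\alpha$.

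Here $v$ and $w$ belong to the template $I_i$, so the recursion is legitimate.

**Conditions.** An $\emptyset$-definable set $O$ of nodes is **open** if, for every $n\in O$:

- **(O1)** every extension of $n$ is in $O$;
- **(O2)** every continuation $w$ of the block of $n$ has an extension $w'$ such that $n[t,w']\in O$ a.s.

The forcing $\mathbb P(I)$ consists of the nonempty sets $\{n:n{\restriction}E\in O\}$, where $E$ is a small subtemplate and $O$ is open for $E$. Smaller sets are stronger conditions. An isomorphism of templates induces an isomorphism of everything just defined.

**Lemma 3.1.**

1. *Restriction preserves validity and extension. A block that adds no point to the second coordinate of any thread $i\in d$ is valid.*
2. *If $u'\geq u$, then $u'$ satisfies (V) for $\alpha\geq\operatorname{ht}(u)$. If $u$ is valid, so is $u'$. Extension is transitive.*
3. *If $v\geq u{\restriction}E$, there is $u'\geq u$ with $u'{\restriction}E=v$.*
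4. *A continuation of $u$ with the scaffold of $u$ has an extension $w$ such that $t\mapsto w(z_t)$ is a kernel.*

*Proof.* Part (1) is immediate.

For (2), induct on the height of the template. Let $u'=u\otimes p$ and $v\geq u'{\restriction}I_i$. For a.e. outcome $t$ of $u$, the part of $v$ following $t$ extends $p_t{\restriction}I_i$. Validity of $p_t$ therefore gives (V) for $\alpha\geq\operatorname{ht}(u)$. By induction $v\geq u{\restriction}I_i$, so validity of $u$ gives (V) for smaller $\alpha$. Transitivity follows by applying this to the blocks $p_t$.

For (3), continue the threads outside $E$ by empty threads.

For (4), the possible heights are bounded below $\theta$, and the union of the possible domains has size $<\theta$. Pad to a common height and domain with zeros and empty threads. The required membership in $K[z]$ and $K_i[z]$ follows from the remark on good models. ∎

**Lemma 3.2.** *In the situation of (V), fix $\alpha$. Let $g(t)$ be the set predicted at $\alpha$ by $(a{\restriction}I_i,v)[t,w]$, or $\emptyset$ if there is none. Then $g$ and the measure of $v$ belong to $K_i^-[z]$.*

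*Proof.* The measure lies in $K[z]$. Enumerate the domain of $v$ by an ordinal. By closure, the tuple of thread functions of $v$ lies in $K_i^-[z]$. Hence so does $t\mapsto(a{\restriction}I_i)^\frown v(t)$, with this indexing. The prediction is a function of this position alone. By (D3), that function belongs to $K[z]$, whatever the parameters of $w$. ∎

## 4. Limits

Call a measure **fine** if, for each $\rho<\theta$, a.s. $\rho\in\operatorname{ran}h_t$.

**Lemma 4.1.** *Let $\gamma<\kappa(|z|)$ be a limit ordinal. Let $\langle\mu_\xi:\xi<\gamma\rangle\in V[z]$ be measures over $z$ of strictly increasing heights $\beta_\xi$, with $\beta_0=|z|$. Suppose $\mu_\zeta=\mu_\xi\otimes\nu_{\xi\zeta}$ for $\xi<\zeta$, and $\nu_{\xi,\xi+1}(t)$ is a.s. fine for $\xi>0$. Put $\alpha=\sup_\xi\beta_\xi$. Then there is a measure $\mu_\gamma$ of height $\kappa(\alpha)$ which has the form $\mu_\xi\otimes\nu_{\xi\gamma}$ for every $\xi<\gamma$.*

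*Proof.* Work over $V[z]$. By uniqueness and completeness, a.e. outcome $t$ at stage $\xi$ satisfies
$$\nu_{\xi\zeta'}(t)=\nu_{\xi\zeta}(t)\otimes\nu_{\zeta\zeta'}\qquad(\xi<\zeta<\zeta'<\gamma).$$
Discard the outcomes where this or fineness fails. Then, $\omega$ times, discard each $t$ such that some $\nu_{\xi\zeta}(t)$ concentrates on discarded outcomes. What remains is a definable set $T$ containing the trivial outcome. For $t\in T$, every $\nu_{\xi\zeta}(t)$ concentrates on extensions of $t$ in $T$.

Let $\mathbb L$ consist of the nonempty definable $L\subseteq T$ with the same property: for $t\in L$, every $\nu_{\xi\zeta}(t)$ concentrates on $L$. Order $\mathbb L$ by inclusion. Say that $t$ forces a statement if $t$ lies in a condition forcing it.

The cone above a nonempty definable set of stage-$\xi$ outcomes in $T$ is a condition. By (D4), a generic filter determines a branch $b=(z_b,h_b)$ of length $\alpha$. Moreover, $t$ forces that $b{\restriction}\beta_\xi$ has each definable property that $t$ has. We may therefore use parameters from $V[z_t]$, reading $\tau(z_t)$ as $\tau(z_b{\restriction}\beta_\xi)$. By completeness, the statements forced by $t$ are closed under conjunctions of length $<\kappa(\beta_\xi)$.

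Every $t\in T$ decides every statement $\varphi$. To see this, let $L_\varphi$ be the set of outcomes forcing $\varphi$. Let $L'$ be the set of $t\in T$ for which some $\nu_{\xi\zeta}(t)$ concentrates on $L_\varphi$. By coherence, $L'$ is a condition or is empty. Every condition contained in $L'$ meets $L_\varphi$, so $L'=L_\varphi$. The same holds for $\neg\varphi$. Thus the outcomes that do not decide $\varphi$ would form a condition if there were any. That is impossible by density.

Now let $\kappa=\kappa(\alpha)$, and let $k:V\to M'$ witness that $\kappa$ is $\lambda$-supercompact. It lifts to each $V[z_t]$, and $k(t)=(z_t,k\circ h_t)$.

For a generic branch $b$, let $\hat z$ be $z_b$ followed by a code for $h_b$, padded with zeros to length $k(\kappa)$. Let $\hat h$ be $k\circ h_b$, also padded with zeros. Then $\hat z$ is a point of $M'$, and $\hat b=(\hat z,\hat h)$ is an outcome in the sense of $M'$. For $t\in T$ at stage $\xi$, put
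$$B\in\nu_{\xi\gamma}(t)\iff t\text{ forces }\big(\hat z,\hat h{\restriction}[\beta_\xi,k(\kappa))\big)\in k(B).$$
By the preceding paragraphs, this is a measure over $z_t$ of height $\kappa$. Let $\mu_\gamma$ be its value at the trivial outcome. The trivial outcome forces a statement exactly when $\mu_\xi$-a.e. $t$ does. Hence $\mu_\gamma=\mu_\xi\otimes\nu_{\xi\gamma}$.

In the GCH variant we must also check that $M'[\hat z]=M'[z][b]$ satisfies GCH. The poset $\mathbb L$ has size at most $\theta^+$. It is $\theta^+$-c.c., since $\theta$ triples describe all outcomes and conditions sharing an outcome are compatible. By fineness, $h_b$ is onto $\theta$. So GCH holds at and above $|\alpha|=|\theta|$. By decision and completeness, every subset of $\beta_\xi$ lies in $M'[z_b{\restriction}\beta_\xi]$, which satisfies GCH. So GCH also holds below $\alpha$. ∎

Fix a scaffold and secrets $S_i$ for it. The **marker** over $(z,d)$ is the following block of height $\kappa(|z|)$ and domain $d$. Its point is $z$ followed by zeros. Its hidden part $h$ enumerates a set chosen by a fine measure on $P_{\kappa(|z|)}(\theta)$ from $K$, and is then zero. Its $i$th thread is
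$$(h^{-1}[S_i],\ \emptyset).$$
Markers are valid, have fine measures, and form a kernel after any block.

**Lemma 4.2.** *In $V[z]$, the valid blocks over $(z,d)$ with a fixed scaffold form a ${<}\kappa(|z|)$-distributive preorder.*

*Proof.* Given a block and fewer than $\kappa(|z|)$ dense open sets, build a chain $\langle u_\xi\rangle$ of strictly increasing heights $\beta_\xi$. Let $u_0$ be trivial, and let $u_1$ extend the given block. At each later successor step, append a marker and then enter the next dense set.

At a limit $\gamma$, put $\alpha=\sup_{\xi<\gamma}\beta_\xi$. Take the measures from Lemma 4.1; by elementarity they can be found in $K[z]$. The domain of $u_\gamma$ is the union of the earlier domains. Each thread is the union of its earlier values, with $\alpha$ added to its second coordinate. Thus $u_\gamma=u_\xi\otimes p^\xi$ for kernels $p^\xi$. We must show that $u_\gamma$ is valid and that each $p^\xi$ is a.s. valid.

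Call a system $\langle u_\xi:\xi\leq\gamma\rangle$ with these markers, kernels and limit threads a *ladder*. A restriction of a ladder is a ladder. By uniqueness of conditional measures, so is the part of a ladder following a.e. outcome of $u_\xi$. It therefore suffices to prove (V) for the last block of every ladder. We induct on the rank of the thread $i$.

Let $a,v,w$ be as in (V). By induction, $u_\gamma{\restriction}I_i$ extends each $u_\xi{\restriction}I_i$. Hence so does $v$. By validity of the $u_\xi$ and completeness, (V) holds below $\alpha$.

Suppose (V) fails at $\alpha$. Then the function $g$ of Lemma 3.2 a.s. equals $X\cap\alpha$. Let $\Delta$ be the interval occupied by the first marker. By fineness,
$$S_i=\{\rho<\theta:\ \rho\in h_t[g(t)\cap\Delta]\text{ for a.e. outcome $t$ of $v$}\}.$$
Thus $S_i\in K_i^-[z]\cap V=K_i^-$, a contradiction. ∎

## 5. Properties of the forcing

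A valid block $u$ over $(z,d)$ **settles** an open set $O$ if, for every position $a$ over $z$ with domain $d$, either $(a,u)\in O$ or no extension of $(a,u)$ is in $O$. A continuation settles $O$ if all its values do.

There are fewer than $\kappa(|z|)$ such positions. So Lemma 4.2 and (D2) give the following.

- Every continuation of a block $u$ has an extension settling any given family of fewer than $\kappa(\operatorname{ht}(u))$ open sets.
- If $n\in O$ and $w$ settles $O$, then $n[t,w]\in O$ a.s.
- Among nodes of level at least $\eta$, an intersection of fewer than $\kappa(\eta)$ open sets is open.

Unions of open sets are open. By (O2), a nonempty open set has nodes with any prescribed scaffold.

**Lemma 5.1.** *Images and preimages of open sets under restriction to a subtemplate are open. For small $E\subseteq I$, the forcing $\mathbb P(E)$ embeds completely in $\mathbb P(I)$. Moreover, $\mathbb P(I)$ is $\theta^+$-c.c.*

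*Proof.* Scaffolds extend, and extensions and continuations lift as in Lemma 3.1(3). This gives (O1) and (O2) for images and preimages. Restriction is onto, so taking preimages is a complete embedding.

Let $\mathcal A$ be an antichain. Take an elementary submodel $N$ of size $\theta$ which includes $V_\theta$, is closed under ${<}\theta$-sequences, and contains $I$, $\mathcal A$ and a scaffold $\mathcal K$. Then $E=N\cap I$ is a subtemplate.

Let $O\in\mathcal A$. Choose $n\in O$ with scaffold $\mathcal K$, over some $z$. The height and measure of its block belong to $N[z]$. So do its threads and thread functions with indices in $E$. By elementarity, there are $O'\in\mathcal A\cap N$ and $n'\in O'\cap N[z]$, over $z$ and with scaffold $\mathcal K$, such that $n'$ includes these same data.

All indices of $n'$ lie in $E$. Add the additional threads of $n'$ to the block of $n{\restriction}E$ as new threads. This gives an extension $n''$ of $n{\restriction}E$ with $n''[t,w]=(n'{\restriction}E)[t,w]$ for all $t,w$. A continuation settling both $O{\restriction}E$ and $O'{\restriction}E$ shows that these sets meet. Since $O'$ is a preimage from $E$, the conditions $O$ and $O'$ meet. Hence $O=O'\in N$. ∎

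It follows that each Boolean value, and each name for a subset of $\theta$, comes from a small subtemplate. Write $[\varphi]$ for the open set of nodes forcing $\varphi$.

The cone above a definable set of positions is open. By (D4), the generic filter determines $\dot z:\theta\to2$ and pairs $(\dot X_i,\dot C_i)$, with $\dot C_i$ closed in $\theta$. A node above $z$ forces that $\dot z{\restriction}|z|$ has every definable property that $z$ has, and likewise for positions.

As in Lemma 4.1, nodes above $z$ may therefore force statements with parameters in $V[z]$. The statements forced by a node over $z$ are closed under conjunctions, in $V[z]$, of length $<\kappa(|z|)$. We also note:

$$\text{If a condition $O$ has a node above $z$, and an open $U$ is dense below $O$, then $O\cap U$ has a node above $z$.}\tag{1}$$

Otherwise, intersect $O$ with the cone above the points of length $|z|$ above which $O\cap U$ has no node. This gives a condition below $O$ that is disjoint from $U$.

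**Lemma 5.2 (Prikry property).**

1. *If $n[t,w]\Vdash\varphi$ a.s. for some continuation $w$, then an extension of $n$ forces $\varphi$.*
2. *Every node has an extension deciding $\varphi$.*

*Proof.* By restricting and lifting, we may assume that $I$ is small. By induction, we may assume the lemma for each $I_i$.

*Claim 1. If $(a,u\otimes p)$ is a node and $(a^\frown u(t),p_t)\Vdash\varphi$ a.s., then $(a,u\otimes p)\Vdash\varphi$.*

Let $O$ be the set of nodes $n$ such that $n'[t,w]\in[\varphi]$ a.s. whenever $n'$ extends $n$ and $w$ settles $[\varphi]$. Then $[\varphi]\subseteq O$, and so $O$ is open. Every nonempty open subset of $O$ meets $[\varphi]$. Therefore $O=[\varphi]$.

In an extension of $u\otimes p$, the part following a.e. $t$ extends $p_t$. Integrating over $t$ shows that $(a,u\otimes p)\in O$. This proves the claim. Validity of $u$ was not needed.

*Claim 2. Let $u$ be valid over $(z,d)$, and let $\mathcal K$ be any scaffold. There is a valid $u^*$ over $(z,d)$ with scaffold $\mathcal K$ such that $(a,u)\Vdash\varphi$ implies $(a,u^*)\Vdash\varphi$, for every $a$.*

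Let $\beta=\operatorname{ht}(u)$. By padding, assume $\beta>|z|$. Replace the hidden part of an outcome of $u$ by a single ordinal coding its tuple of threads, using (D2). Push the measure forward. By (D3), the new measure and decoding functions lie in $K[z]$. They give a block $\bar u$ with scaffold $\mathcal K$ which produces the same distribution of points and threads as $u$. It need not be valid.

Choose a continuation $p$ with scaffold $\mathcal K$ which settles $[\varphi]$. Require also that it settles the preimages of $[\xi\in\dot s^i_\alpha]$ and $[\xi\notin\dot s^i_\alpha]$ for all $i\in d$ and $\xi<\alpha<\beta$. By induction, each node $(c,p(z')){\restriction}I_i$ then decides these statements. Pad $p$ to a kernel, and put $u^*=\bar u\otimes p$.

Lemma 3.1(2) gives (V) for $u^*$ at and above $\beta$. For the part below $\beta$, fix $i$ and $a$. Validity of $u$ implies that, for a.e. $t$, the node $(a,\bar u)[t,p]{\restriction}I_i$ refutes $X\cap\alpha$ at every $\alpha\in C\cap[|z|,\beta)$.

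These refutations amount to membership in fewer than $\kappa(\beta)$ open sets. They persist under extension by (O1). By (O2), no continuation of such an extension can a.s. reverse any of them. Integrating over $t$ gives (V) below $\beta$. So $u^*$ is valid, and Claim 1 gives the required implication.

For (1), apply Claim 2 to each value of $w$, changing its scaffold to that of $n$. Pad to a kernel and apply Claim 1.

For (2), let $O$ be the set of nodes with no extension in $[\varphi]$. If $n\in O$ and $w$ settles $[\varphi]$, then $n[t,w]\in O$ a.s., by (1). Thus $O$ is open and disjoint from $[\varphi]$. Its members force $\neg\varphi$. ∎

**Lemma 5.3.** *Every node of level $\eta$ has an extension forcing $\mathcal P(\eta)\subseteq V[\dot z{\restriction}\eta]$. The cardinal $\theta$ remains inaccessible.*

*Proof.* Let $\dot y\subseteq\eta$ name a counterexample if there is one. By Lemmas 4.2 and 5.2, an extension of the node decides all bits of $\dot y$. It then forces $\dot y\in V[\dot z{\restriction}\eta]$. This proves the first assertion, and shows that $2^\eta<\theta$ is forced for all $\eta<\theta$.

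For regularity, work in a small subtemplate. Let $\dot\xi$ name an ordinal below $\theta$, and put $U=\bigcup_{\beta<\theta}[\dot\xi<\beta]$. Let $O$ be the set of nodes with no extension in $U$.

Suppose $n\in O$ and $w$ settles $U$. If $n[t,w]\in U$ a.s., then by (D3) a single $\beta$ works. This contradicts Lemma 5.2(1). So $O$ is open. It misses the dense set $U$, and is therefore empty.

Now let $\dot f:\gamma\to\theta$ with $\gamma<\theta$. By Lemma 4.2, a node of level at least $\gamma$ has an extension bounding each value of $\dot f$. The sequence of bounds lies in some $V[z]$, where $\theta$ is regular. ∎

## 6. The failure of diamond

For $i\in I$ and $\eta<\theta$, let $P_{i,\eta}$ consist of the nodes $(a,u)$ of level at least $\eta$, with $i\in\operatorname{dom}a$, that satisfy:

> if $(X,C)$ is thread $i$ of $a$, then $(a,u){\restriction}I_i$ refutes $X\cap\alpha$ at every $\alpha\in C\setminus\eta$.

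**Lemma 6.1.** *The set $P_{i,\eta}$ is open. It is forced that $\dot C_i$ is a club and that $\dot X_i\cap\alpha\neq\dot s^i_\alpha$ for all large enough $\alpha\in\dot C_i$.*

*Proof.* (O1) is clear. For (O2), extend the given continuation so that it decides every $\xi\in\dot s^i_\alpha$ with $\xi<\alpha<\operatorname{ht}(u)$, as in Claim 2. The old refutations a.s. persist. At the new points of $C$, validity a.s. excludes prediction, so these are refuted too.

Every condition contains a node with $i$ in the domain of its position. If its level is $\eta$, it belongs to $P_{i,\eta}$ vacuously. This proves the eventual inequality.

The limit construction of Lemma 4.2, with $\gamma=\omega$, adds arbitrarily large points to $C_i$. Hence $\dot C_i$ is unbounded. ∎

Appending a point to just one $X_i$ is a valid extension. So $\dot X_i\mathbin\triangle\dot X_l$ is forced to be unbounded whenever $i\ne l$.

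Call $I$ **saturated** if, for each small $E\subseteq I$ and each nice $\mathbb P(E)$-name $\dot s$ for a guessing sequence, there are at least $\theta^+$ indices $i$ with $I_i=E$ and $\dot s^i=\dot s$. Every template extends to a saturated one in $\theta^+$ steps.

By Lemmas 5.1, 5.3 and 6.1, *if $I$ is saturated, then $\mathbb P(I)$ forces that $\theta$ is inaccessible and $\Diamond_\theta$ fails.*

**Proof of Theorem B.** Force with a saturated template in the GCH variant. By Lemma 5.3, for each $\eta<\theta$, all subsets of $\eta$ lie in an inner model of GCH. So GCH holds below $\theta$.

Choose a regular $\chi>\theta^+$ larger than the size of the forcing, and then force with $\mathrm{Col}(\theta^+,\chi)$. This gives GCH at and above $\theta$. It adds no subsets of $\theta$, so $\Diamond_\theta$ still fails. ∎

## 7. Indescribability

We now use the original definition of a point, and assume that $\theta$ is supercompact.

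**Lemma 7.1.** *Let $I$ and $J$ be saturated templates with a common small subtemplate $E$. Let $O\in\mathbb P(E)$. Let $\varphi$ be a second-order statement about $(\theta,<)$ whose parameters are $\mathbb P(E)$-names for relations. Then $O$ forces $\varphi$ in $\mathbb P(I)$ if and only if it does so in $\mathbb P(J)$.*

*Proof.* Every small $D$ with $E\subseteq D\subseteq J$ embeds over $E$ onto a subtemplate of $I$. Construct the embedding by recursion, choosing unused indices by saturation. The same holds with $I$ and $J$ exchanged.

Now induct on $\varphi$, built from first-order statements by negation and second-order universal quantification. First-order statements are absolute. If $O$ fails to force a negation or a universal statement, this is witnessed by a condition or a name from some small $D$. Transfer $D$ and apply the induction hypothesis. ∎

### The setting

Fix a saturated $I$ and a small $E\subseteq I$. Take $\lambda'$ so large that $V_{\lambda'}$ contains $I$, all templates on subsets of $\theta$, and their forcings. Let $j:V\to M$ witness that $\theta$ is $|V_{\lambda'}|$-supercompact, and put $\theta^*=j(\theta)$.

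In $M$ we have both the original construction at $\theta$ and its image at $\theta^*$. We call objects of the latter **starred**.

**A special scaffold.** Fix a good model $K$. For $S\subseteq\theta$, let
$$K(S)=\{f(S):f\in K\text{ is a function on }\mathcal P(\theta)\}.$$
This is a good model. By recursion on $i\in E$, let $S_i^-$ code $\langle S_l:l\prec i\rangle$. Let $S_i$ code $S_i^-$ together with a subset of $\theta$ outside $K(S_i^-)$. Put $K_i^-=K(S_i^-)$ and $K_i=K(S_i)$.

This defines a scaffold $\mathcal K$ on $E$, with secrets $S_i$. Every member of $K_i[z]$ is $f(S_i)$ for some $f\in K[z]$. Note also that $V^M_{\theta^*}\subseteq j(K)$.

**Copies.** In $M$, let
$$J_0=\{(i,s):i\in E,\ \ s:\{l:l\preceq i\}\to\mathcal P(\theta^*)\}.$$
Put $(l,s')\prec(i,s)$ if $l\prec i$ and $s'\subseteq s$. The predecessors of $(i,s)$ form a copy of $E_i$. Give $(i,s)$ the corresponding copy of $\dot s^i$.

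This is an unstarred template. Extend it to a saturated template $J\in j(K)$ of size at most $2^{\theta^*}$. The **true copy** of $E$ is given by
$$\iota(i)=\big(i,\langle j(S_l):l\preceq i\rangle\big).$$

**Records.** Fix an $M$-supercompact $\kappa^*$ with $|V_{\lambda'}|<\kappa^*<\theta^*$. Let $k:M\to M'$ be the ultrapower by a normal measure, chosen in $j(K)$, on $P_{\kappa^*}(\beth_9(\theta^*))$.

A **record** is a pair $r=(z^*,h^*)$. Here $z^*$ is a starred point of length $\kappa^*$, and $h^*:[\theta,\kappa^*)\to\theta^*$ belongs to $M[z^*]$. By padding $h^*$ with zeros below $\theta$, we regard $r$ as a starred outcome over any unstarred point $z\subseteq z^*$.

For $G$ generic for $\mathbb P(J)$ over $M$, define a record $\hat G=(\hat z,\hat h)$ in the sense of $M'$ as follows.

- The point $\hat z$ has length $k(\kappa^*)$. It consists of $z_G$, followed by a code for $\theta^*$, the family $\langle(X_y,C_y):y\in J_0\rangle$, and $G$.
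- We set $\hat h(\theta+\xi)=k(\xi)$ for $\xi<\theta^*$. All other values are zero.

Thus $M'[\hat z]=M'[G]$.

Records are decoded as follows. Read from $z^*$ an ordinal $\delta$ and a family of threads, in the format just used. For $i\in E$, put
$$s(l)=\{\xi<\delta:h^*(\theta+\xi)\in j(S_l)\}\qquad(l\preceq i).$$
Let $T_i(r)$ be the member of the family indexed by $(i,s)$, with $\theta$ added to its second coordinate. Then $T_i\in j(K_i)$, and
$$k(T_i)(\hat G)=(X_{\iota(i)},\,C_{\iota(i)}\cup\{\theta\}).\tag{2}$$

### The main lemma

Let $A\subseteq E$ be a subtemplate, and let $x$ be a position for $A$ over an unstarred point $z_0$. To *overwrite by $x$* means to replace the part below $|z_0|$ of each thread indexed in $\operatorname{dom}x$ by the corresponding thread of $x$. We use two operations.

- For a record $r$ above $z_0$, let $c(r)$ be the starred position with domain $j[A]$ whose thread $j(i)$ is $T_i(r)$, overwritten by $x$.
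- Let $n$ be a node of $J$ above $z_0$ whose position has $\iota[\operatorname{dom}x]$ in its domain. Let $m(n)$ be its restriction to $\iota[A]$, identified with a node of $A$ and overwritten by $x$.

Validity of a block does not depend on the position, so $m(n)$ is a node. The preimage under $m$ of an open set is open, as in Lemma 5.1. Here $x$ is represented by a term, according to our convention on parameters.

**Lemma 7.2.** *Let $\langle v_r\rangle$ be a starred kernel on the records above $z_0$, for the template $j(A)$ and the scaffold $j(\mathcal K{\restriction}A)$, with $v_r$ over $(z^*,j[A])$. Let $w$ be a continuation for its common height and domain. Let $O,O^-$ be disjoint open sets for $A$. Put*
$$B=\{r:\ v_r\text{ is valid and }(c(r),v_r)[t,w]\in j(O^-)\text{ for a.e. }t\}.$$
*Then no node $n$ with $m(n)\in O$ forces $\hat G\in k(B)$.*

*Proof.* Induct on the height of $A$. Suppose that some node is a counterexample. We will extend a node of $j(O)$ so that it a.s. produces a record in $B$.

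Let $O'=[\hat G\in k(B)]\cap m^{-1}[O]$. This condition comes from a small $D\subseteq J$ containing $\iota[E]$. Work in $D$ for the moment.

**Step 1: a block in which only the true copy is active.**

Choose $(a,u^0)\in O'$ above $z_0$ whose scaffold extends the copy of $\mathcal K{\restriction}A$ on $\iota[A]$. By (O2), the node $m(a,u^0)$ has a continuation $p$, with scaffold $\mathcal K{\restriction}A$, that a.s. leads into $O$.

Pad $p$ to a kernel. Lift it to $\tilde p$ on $D$ by continuing the other threads with empty threads. Then $(a,u^0\otimes\tilde p)\in O'$. Choose a continuation $w_0$ of this node that a.s. leads into $O'$.

Fix an outcome of $u^0$ in both of the resulting measure-one sets. Let $b$ be the position it produces, over a point $z_1$. Let $u$ and $\tilde u$ be the corresponding values of $p$ and $\tilde p$. Then
$$(m(b),u)\in O,\qquad (b,\tilde u)[t,w_0]\in O'\ \text{ for a.e. }t.\tag{3}$$
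Put $\beta=\operatorname{ht}(u)$. Write the thread functions of $u$ as $F_i=f_i(S_i)$, with $f_i\in K[z_1]$.

By (D3), $u$ and $j(u)$ produce the same distribution of points and threads, when $i$ is identified with $j(i)$.

**Step 2: a measure on records that does not use the starred secrets.**

Fix an injection $q:J\to\mathcal P(\theta^*)$ in $j(K)$. Since $|D|\le\theta$, there is $\epsilon<\theta^*$ such that $y\mapsto q(y)\cap\epsilon$ is injective on $D$. Choose an isomorphism $\pi_0:\bar D\to D$, where $\bar D$ is a template on a subset of $\theta$. Define a partial map from $J$ to $\bar D$ by
$$\operatorname{role}(y)=\bar y\iff q(y)\cap\epsilon=q(\pi_0(\bar y))\cap\epsilon.$$
This map belongs to $j(K)$, because it is defined from $q$ and an element of $V^M_{\theta^*}$.

A **placement** is an embedding $\pi\in M$ of $\bar D$ onto a subtemplate of $J$ such that $\operatorname{role}\circ\pi$ is the identity. In particular, $\pi_0$ is a placement.

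Let $t$ be an outcome of $j(u)$. To each $y$ with $\pi_0(\operatorname{role}(y))\in\operatorname{dom}\tilde u$, assign a thread $\ell_t(y)$ on $[0,\beta)$:

- Start with the thread that $b$ assigns to $\pi_0(\operatorname{role}(y))$, if there is one.
- If $\pi_0(\operatorname{role}(y))=\iota(i)$ with $i\in A$, and $y=(i,s)\in J_0$, continue with $j(f_i)(s(i))(t)$.
- Otherwise, or if that value is not a suitable thread, continue with the empty thread.

For a placement $\pi$, let $n_\pi^t$ be the node of $\pi[\bar D]$ over $z_t$ whose position is given by $\ell_t$ and whose block is the copy of $w_0(z_t)$.

The assignment $(t,\pi)\mapsto n^t_\pi$ belongs to $j(K)[z_1]$. Indeed, it uses only the role map, the functions $j(f_i)$, and the copies on $\bar D$ of $b$, $\operatorname{dom}\tilde u$, $w_0$ and $\iota$. Those copies have rank below $\theta^*$.

On the true copy, $j(f_i)(s(i))=j(F_i)$. So by (3),
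$$n^t_{\pi_0}\in O'\quad\text{for a.e. outcome $t$ of $j(u)$.}\tag{4}$$

Let $\Pi\in M$ be a nonempty set of fewer than $\kappa(\beta)$ placements. The nodes $n_\pi^t$, for $\pi\in\Pi$, are restrictions of a single node of $J$. To obtain it, use their common measure, give each index the scaffold models and thread function of its role, and extend the scaffold to $J$. The block is valid because (V) concerns one index and its predecessors, and these lie in a single placement.

By Lemmas 4.2 and 5.2, this node has an extension deciding $\hat G\in k(Y)$ for all $Y$ in any given family $\mathcal Y$ of fewer than $\kappa(\beta)$ definable sets of records. Choose such an extension for each pair $(\Pi,\mathcal Y)$.

In $M[z_t]$, the cardinal $\kappa(\beta)$ is supercompact. So there is a $\kappa(\beta)$-complete ultrafilter on the directed set of pairs $(\Pi,\mathcal Y)$ that contains all final segments. Take the limit of the decisions along it. This gives a measure $\sigma_t$ over $z_t$, concentrating on records, with the following property.

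> $(*)$ For each placement $\pi$ and each $Y\in\sigma_t$, there is a node of $J$ over $z_t$ which forces $\hat G\in k(Y)$ and whose restriction to $\pi[\bar D]$ extends $n_\pi^t$.

All parameters of this requirement lie in $j(K)[z_1]$. By elementarity, we may take $t\mapsto\sigma_t$ in $j(K)[z_1]$.

Let $\Sigma_t$ be the starred block over $(z_t,j[\operatorname{dom}u])$ with measure $\sigma_t$, domain $j[A]$, and threads $T_i(r)$. For $i\in\operatorname{dom}u$, only the part of $T_i(r)$ from $\beta$ on is used. Then $\Sigma$ is a kernel after $j(u)$.

**Step 3: each $\Sigma_t$ is valid.**

Fix $i\in\operatorname{dom}u$ and data as in (V). These are a position $x'$ over $z_t$, an extension of $\Sigma_t{\restriction}j(A_i)$ by a kernel $\langle v'_r\rangle$, and a continuation $w'$. Let $(X,C)$ denote $T_i(r)$ overwritten by $x'$. We must consider the points of $C\cap[\beta,\theta]$.

*Suppose (V) fails at $\theta$.* By Lemma 3.2, $X$ is a.s. given by a function in $j(K_i^-)[z_t]$. The sets in the family coded by $r$ a.s. have pairwise unbounded differences. Hence the index $(i,s)$ of $T_i(r)$ is also a.s. given by a function in $j(K_i^-)[z_t]$. By the definition of $\hat h$,
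$$j(S_i)=\{\rho<\theta^*:\text{ a.s. }\rho=h^*(\theta+\xi)\text{ for some }\xi\in s(i)\}.$$
So $j(S_i)\in j(K_i^-)$, a contradiction.

*Suppose (V) fails below $\theta$.* Let $Y$ be the set of records $r$ such that $v'_r$ is valid and, for some $\alpha\in C\cap[\beta,\theta)$, the node reached by $v'_r$ and $w'$ a.s. predicts $X\cap\alpha$. The measures of the $v'_r$ are $\theta^+$-complete, so $Y\in\sigma_t$.

Let $m'$ be the overwriting map for $(A,x')$. Apply $(*)$ with $\pi_0$. The resulting node has level $\beta$, so it belongs to the open set
$$[\hat G\in k(Y)]\ \cap\ (m')^{-1}[P_{i,\beta}].$$
By (1), this set contains a node $n'$ above $z_t$ which decides a witnessing $\alpha$ and has level greater than $\alpha$. By (2), the position of $m'(n')$ determines $X\cap\alpha$ and has $\alpha\in C$.

Since $m'(n')\in P_{i,\beta}$, the node $m'(n'){\restriction}A_i$ decides some statement $\xi\in\dot s^i_\alpha$ in disagreement with $X$. Let $O_1$ be the open set for $A_i$ making this decision, and let $O_1^-$ be the open set making the opposite one.

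A starred node predicting $X\cap\alpha$ belongs to $j(O_1^-)$. Thus $n'$ is a counterexample to the lemma for the data
$$A_i,\quad x'{\restriction}A_i,\quad \langle v'_r\rangle,\quad w',\quad O_1,\quad O_1^-.$$
This contradicts the induction hypothesis. So $\Sigma_t$ is valid.

**Step 4: the contradiction.**

By (4) and $(*)$, we have $B\in\sigma_t$ for a.e. $t$. By (2) and $(*)$, the position $j(m(b))^\frown j(u)(t)^\frown\Sigma_t(r)$ is a.s. equal to $c(r)$.

Consequently
$$n^+=\big(j(m(b)),\ j(u)\otimes\Sigma\otimes v\big)$$
extends $j(m(b),u)$, and so belongs to $j(O)$. By the definition of $B$, the continuation $w$ a.s. leads from $n^+$ into $j(O^-)$. By (O2), an extension of $w$ a.s. leads into $j(O)$. By (O1), it still leads into $j(O^-)$. But these sets are disjoint. ∎

### Proof of Theorem A

Let $I$ be saturated. We already know that $\mathbb P(I)$ is $\theta^+$-c.c. and forces that $\theta$ is inaccessible and $\Diamond_\theta$ fails.

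Suppose $O_0$ forces $(\theta,<,\dot R)\models\varphi$, where $\varphi$ is second-order and $\dot R$ names a relation. It suffices to find a condition below $O_0$ forcing that $\varphi$ holds in $(\alpha,<,\dot R{\restriction}\alpha)$ for some $\alpha<\theta$.

Choose a small $E$ supporting $O_0$ and $\dot R$, and use the setting above. Let $\Psi$ consist of the statement $O_0\in\dot G$, the statements $\vec\xi\in\dot R$, and their negations. Choose a starred continuation $w$, for height $\kappa^*$ and domain $j[E]$, such that every node $(a,w(z^*))$ decides $j(\psi)$ for all $\psi\in\Psi$. This is possible because $|\Psi|=\theta<\kappa^*$.

Let $G$ be generic for $\mathbb P(J)$ over $M$ and contain the true copy of $O_0$. Let $G_\iota$ be the induced generic filter on $\mathbb P(E)$, and put $R=\dot R^{G_\iota}$. By Lemma 7.1, $(\theta,<,R)\models\varphi$ in $M[G]$. This also holds in $M'[\hat z]=M'[G]$, which has the same subsets of $\theta$.

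Apply Lemma 7.2 with $A=E$, the empty position $x$, the trivial kernel, and the pairs $O=[\psi]$, $O^-=[\neg\psi]$. It follows that, in $M'$, the node
$$n^*=\big(k(c)(\hat G),\ k(w)(\hat z)\big)$$
forces $kj(\psi)$ for every $\psi\in\Psi$ true of $G_\iota$.

Extend its scaffold to $kj(I)$. Its level exceeds $\theta$, so we may conjoin these statements. Thus $n^*$ forces that $kj(O_0)$ is in the generic filter and that $kj(\dot R){\restriction}\theta=R$. By Lemma 5.3, an extension of $n^*$ also forces that every subset of $\theta$ lies in $M'[\hat z]$. That extension forces
$$(\theta,<,kj(\dot R){\restriction}\theta)\models\varphi.$$

So, in $M'$, some condition below $kj(O_0)$ forces that $\varphi$ reflects to an ordinal below $kj(\theta)$. By elementarity of $kj$, some condition below $O_0$ forces that $\varphi$ reflects below $\theta$. ∎

## 8. Concluding remarks

Weak compactness and the failure of diamond are both $\Pi^1_2$ properties. In the model of Theorem A, therefore, stationarily many cardinals below $\theta$ are weakly compact and carry no diamond sequence.

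Goldberg [6] proved that $\Diamond_\theta$ holds at an inaccessible $\theta$ if some cardinal at most $\theta$ is $\theta$-strongly compact. Our forcing must therefore destroy the strong compactness of the cardinals below $\theta$. The proof uses their supercompactness only in small forcing extensions.

We do not claim that the large cardinal hypotheses are optimal. We also do not obtain GCH and weak compactness in the same model, and we do not address weak diamond.
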